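\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{introdef}{Definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{mini}[theorem]{}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\B}{\mathbf B}
\newcommand{\U}{\mathbf U}
\newcommand{\p}{\mathbf p}
\newcommand{\hh}{\mathbf h}
\newcommand{\al}{\boldsymbol\alpha(m)}
\newcommand{\Hm}{\mathscr H^m}
\newcommand{\Lm}{\mathscr L^m}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\spt}{spt}
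\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title{Almost everywhere regularity of integral varifolds\\ in Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Stationary integral varifolds in smooth Riemannian manifolds are shown to be smooth submanifolds of constant multiplicity near almost every point of their support, in all dimensions and codimensions. The same holds whenever the mean curvature is a smooth function of position and tangent plane. The regular points are exactly those at which the support is pointwise differentiable of every order.

The main step is an induction on scales. It extends a recent one-sided excess estimate from stationary varifolds in Euclidean space to varifolds with small mean curvature.
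\end{abstract}

\paragraph{MSC-classes 2020} 49Q20 (Primary); 53A10, 35B60 (Secondary).

\section{Introduction}

\emph{Throughout, $m$, $n$, and $Q$ are positive integers with $m<n$.} The results are stated in Subsection~\ref{ss:results} and compared with earlier work in Subsection~\ref{ss:history}. Their proof is outlined in Subsection~\ref{ss:proof}.

\subsection{Notation}

The notation follows Federer \cite{Fed} and Allard \cite{All}. Thus $\U(a,r)$ and $\B(a,r)$ are open and closed balls, and $\al=\Lm\B(0,1)$. Planes are identified with the orthogonal projections onto them. If $V$ is an $m$ dimensional integral varifold, then $\mu=\|V\|$, its density is $\Theta$, its tangent plane at $z$ is $S$, and $\delta V(\theta)=\int\Div_S\theta\ud\mu$. Points of $\R^n=\R^m\times\R^{n-m}$ are written $z=(x,y)$, and $\p(z)=x$.

Given a reference plane $\Pi$, put $\beta=(1-\Pi S)|\Pi$, $b=\tr\beta$, and $S'=\Pi^\perp S|\Pi$. Then
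\[
0\le\beta\le1,\qquad |S'\xi|^2\le\beta\xi\cdot\xi,\qquad b=\tr(\Pi^\perp S)=\tfrac12|S-\Pi|^2 .
\]
Positive constants $C$ and $c$ may change from line to line. Unless stated otherwise they depend only on $n$ and $Q$.

\subsection{Results}\label{ss:results}

\begin{introdef}
Suppose $U\subset\R^n$ is open, $\hh:U\times\mathbf G(n,m)\to\R^n$, and $V\in\mathbf{IV}_m(U)$. Then $V$ \emph{has mean curvature $\hh$} if $\delta V(\theta)=-\int\hh(z,S)\cdot\theta(z)\ud\mu$ for all test fields $\theta$. A point of $\spt\mu$ is \emph{regular} if, near it, $V$ is a constant multiple of a smooth embedded submanifold.
\end{introdef}

Following Menne \cite{Men}, a set $A$ is \emph{pointwise differentiable of order $k$ at $a$} if some submanifold $B$ of class $k$ through $a$ satisfies, as $r\to0$,
\[
\sup_{\B(a,r)}|\dist(\cdot,A)-\dist(\cdot,B)|=o(r),\qquad \sup_{A\cap\B(a,r)}\dist(\cdot,B)=o(r^k).
\]

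\begin{thmA}[see \ref{proofA}]
Suppose $\hh$ is of class $\infty$ and $V\in\mathbf{IV}_m(U)$ has mean curvature $\hh$.

Then the following two statements hold.
\begin{enumerate}
\item A point of $\spt\mu$ is regular if and only if $\spt\mu$ is pointwise differentiable of every positive integer order there.
\item $\Hm$ almost all points of $\spt\mu$ are regular.
\end{enumerate}
\end{thmA}

\begin{corB}[see \ref{proofB}]
Suppose $V$ is an $m$ dimensional stationary integral varifold in a smooth Riemannian manifold.

Then, outside a closed set of $\Hm$ measure zero, $V$ is a smooth embedded minimal submanifold with locally constant multiplicity.
\end{corB}

This applies in particular to the varifolds which Almgren's min-max theory produces in every closed Riemannian manifold, in every dimension and codimension; see Pitts \cite{Pit}.

\subsection{Earlier work}\label{ss:history}

Allard \cite{All} proved that the regular points are dense. He also showed that bounded mean curvature does not imply almost everywhere regularity \cite[8.1\,(2)]{All}. Menne proved second order rectifiability \cite{Men13} and asked whether stationarity in $\R^n$ implies pointwise differentiability of every order almost everywhere \cite[\S1.5]{Men}. Brena, De~Lellis, and Franceschini obtained smooth rectifiability and approximation to infinite order in that case \cite{BDF}. Brena, Decio, and De~Lellis \cite{BDD} proposed to reach regularity from there by unique continuation.

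Two recent preprints of OpenAI settle the Euclidean problem. The first \cite{AE} proves almost everywhere regularity for stationary integral varifolds in $\R^n$ and, by taking cones, in round spheres. The second \cite{Dim} bounds the dimension of the singular set in $\R^n$ by $m-1$. Other metrics are not covered. Isometric embedding does not reduce them to the Euclidean case, because it creates mean curvature. Moreover, De~Lellis, Hirsch, Lihn, and Spolaor \cite{DHLS} showed that, in smooth metrics, infinite topology can accumulate at a point with a planar tangent cone.

The present proof takes one result from \cite{AE}, stated in \ref{thm:cited}; it concerns stationary varifolds near a plane in $\R^n$. All other results used are classical. The bound $m-1$ on the dimension is not proved here.

\subsection{Outline of the proof}\label{ss:proof}

Near a plane of multiplicity $Q$, let $M$ be the excess of mass and $D$ the excess of tilt. Frequency arguments need the inequality $2M\le D$. For an excess of size $e^{-T}$, its relative error must be integrable in $T$. Theorem~\ref{thm:signed} proves this for varifolds with small mean curvature.

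Compactness transfers the estimate of \cite{AE} to such varifolds, but only for bounded $T$. This starts an induction. If the estimate fails at level $T$, the inductive hypothesis forces $2M-D$ to be small \emph{in absolute value}, at all relevant scales and at most points. Almgren's frequency \cite{Alm} is then almost monotone even where it is small. Consequently very little excess can concentrate further, and the estimate holds after all.

Next, $V$ is compared with smooth solutions of the prescribed mean curvature equation. Each solution can be corrected so that its distance from $V$ is controlled by the thickness of the support, see \ref{lem:correct}. A three spheres inequality, see \ref{lem:three}, then shows that the thickness can vanish to infinite order only at regular points. No centre manifold is needed.

\subsection{Organisation of the paper}

Section~\ref{s:pre} contains preliminaries. Section~\ref{s:signed} carries out the induction on scales. Section~\ref{s:fits} treats curved comparison surfaces, and Section~\ref{s:uc} proves unique continuation and the main results.

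\section{Preliminaries}\label{s:pre}

This section collects local facts on almost horizontal varifolds, see \ref{lem:good} and \ref{lem:bal}, and a covering lemma, see \ref{lem:whit}. Here and in Section~\ref{s:signed}, $\Pi=\R^m\times\{0\}$.

\begin{mini}\label{mono}
If $V$ is integral, $\|\delta V\|\le\kappa\mu$ near $\B(z,r)$, and $z\in\spt\mu$, then $\Theta(z)\ge1$ and $\mu\B(z,r)\ge e^{-\kappa r}\Theta(z)\al r^m$; see \cite[5.1, 8.6]{All}. In particular $\Hm\llcorner\spt\mu\le\mu$.
\end{mini}

\begin{definition}
A \emph{$\kappa$ varifold over} an open set $O\subset\R^m$ is a $V\in\mathbf{IV}_m(O\times\R^{n-m})$ of finite mass with $\|\delta V\|\le\kappa\mu$. One puts
\[
M=\p_\#\mu-Q\Lm,\qquad D=\p_\#(b\mu),\qquad\sigma=2M-D .
\]
A ball $\B(x,r)$ is \emph{balanced} if $|M\B(x,s)|\le\frac12\al s^m$ for $s\in\{r/2,r\}$. A \emph{weight on} $\B(x,r)$ is a function $w:\R^m\to[0,1]$ supported in that ball with $\Lip w\le1/r$.
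\end{definition}

\begin{mini}\label{compact}
By \ref{mono}, $\spt\mu$ is bounded over compact subsets of $O$, so test fields need no vertical cutoff.

Suppose $V_j$ are $\kappa_j$ varifolds over $\U(0,r)$ with bounded masses, $\kappa_j\to0$, and $s<r$. By \ref{mono}, over $\U(0,s)$ each $V_j$ is a sum of boundedly many $\kappa_j$ varifolds whose supports have bounded diameter. Translating these parts vertically does not change $M$ or $D$. After such translations and passing to a subsequence, the parts converge to stationary integral varifolds \cite[6.4]{All}, and their supports converge by \ref{mono}. If the tilt tends to zero, the limits are finite sums of horizontal discs with integer multiplicities.
\end{mini}

\begin{lemma}\label{lem:good}
Suppose $V$ is a $\kappa$ varifold over $O$, $\eta$ is sufficiently small, and at every point $x$ of a Borel set $G\subset O$
\[
\limsup_{s\to0}s^{-m}D\B(x,s)\le\eta,\qquad\limsup_{s\to0}s^{-m}|M\B(x,s)|\le\tfrac12\al .
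\]

Then $0\le M\le D$ and $\sigma\le C\eta D$ on $G$.
\end{lemma}

\begin{proof}
On $G$ the measure $\p_\#\mu$ is absolutely continuous. The Jacobian $\iota=\det(1-\beta)^{1/2}$ satisfies $0\le1-\iota\le b$ and $2(1-\iota)-b\le Cb^2$. By the area formula, $\p_\#(\iota\mu)=N\Lm$ with $N$ integer valued. Comparing densities gives $|N-Q|\le\frac12+C\eta$, hence $N=Q$ almost everywhere in $G$. Thus $M=\p_\#((1-\iota)\mu)$ on $G$. By the area formula again, $b$ is at most the density of $D$ at $\mu$ almost every point over $G$. Hence $b\le C\eta$ there.
\end{proof}

\begin{lemma}\label{lem:bal}
There exists $\eta_0>0$ with the following property.

If $V$ is a $\kappa$ varifold over a neighbourhood of a balanced ball $\B(x,r)$, $\kappa r\le\eta_0$, and $D\B(x,r)\le\eta_0r^m$, then the following three statements hold.
\begin{enumerate}
\item Every ball in $\B(x,3r/4)$ of radius at least $r/100$ is balanced.
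\item For some set $P$ of at most $Q$ points, the Hausdorff distance between $\spt\mu\cap\p^{-1}\B(x,r/2)$ and $\B(x,r/2)\times P$ is at most $r/20$.
\item $|M|\B(x,r/2)\le CD\B(x,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statements (1) and (2) follow from \ref{compact} by contradiction, since the limit discs have total multiplicity $Q$.

For (3) one may assume $r^{-m}D\B(x,r)$ to be much smaller than $\eta_0$. For $x'\in\B(x,r/2)$ let $s(x')$ be the supremum of $0$ and those $s\le r/4$ with $D\B(x',s)>\eta_0s^m$. Then $s(x')\le r/100$. Iterating (1), $\B(x',s)$ is balanced for $s(x')<s\le r/4$. If $s=s(x')>0$, it follows that $|M|\B(x',5s)\le Cs^m\le CD\B(x',s)$, and Vitali's covering lemma handles these points. The remaining points are handled by \ref{lem:good}.
\end{proof}

\begin{lemma}\label{lem:whit}
Suppose $\tau$ is a finite Radon measure over $\R^m$, $\eta>0$, and $\Omega$ is the union of all balls $\U(x,r)$ with $\tau\U(x,r)>\eta r^m$. Let $\varrho=\dist(\cdot,\R^m\setminus\Omega)$, and suppose $R\ge C(\tau(\R^m)/\eta)^{1/m}$ with $C$ large.

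Then the following three statements hold.
\begin{enumerate}
\item $\Lm(\Omega)\le C\tau(\R^m)/\eta$, $\varrho\le R/10$, and $\tau\B(x,s)\le C\eta s^m$ whenever $s\ge\varrho(x)/10$ and $s>0$.
\item If $\eta'\le c\eta$ and $\tau\B(x,s)\le\eta's^m$ for $s\ge r$, then $\Lm(\Omega\cap\B(x,r))\le C(\eta'/\eta)r^m$ and $\varrho\le2r$ on $\B(x,r)$.
\item Let $\varphi:\R^m\to[0,1]$ be Lipschitzian with compact support and \emph{adapted}, that is, $\varrho|\nabla\varphi|\le C$. Let $N$ be the $R$ neighbourhood of $\{\varphi>0\}$. Suppose a signed Radon measure $\sigma$ satisfies $\int w\ud\sigma\le\delta\eta r^m$ for all weights $w$ on balls $\B(x,r)$ with $x\in\Omega\cap N$ and $r=\varrho(x)/10$. Then
\[
\int_\Omega\varphi\ud\sigma\le C\delta\,\tau(\Omega\cap N).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The bounds on $\Lm$ follow from Vitali's covering lemma; in (2), the defining balls which meet $\B(x,r)$ have radius less than $r$. These bounds imply those on $\varrho$. If $s\ge\varrho(x)/10$, then $\U(x,11s)$ is not contained in $\Omega$, which completes (1).

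For (3), take a Whitney partition of unity $\chi_i$ on $\Omega$, supported in balls $\B(x_i,r_i)$ of bounded overlap with $r_i=\varrho(x_i)/10$; see \cite[3.1.13]{Fed}. Each $c\varphi\chi_i$ is a weight. The balls meeting $\{\varphi>0\}$ satisfy $\eta\sum r_i^m\le C\tau(\Omega\cap N)$, by Vitali's lemma again.
\end{proof}

\section{The signed estimate with mean curvature}\label{s:signed}

In this section the estimate \ref{thm:cited} is extended to varifolds with small mean curvature, see \ref{thm:signed}.

\begin{theorem}[{OpenAI \cite[Theorem 3.1]{AE}}]\label{thm:cited}
Suppose $K\ge1$ and $T$ is sufficiently large in terms of $n$, $Q$, and $K$. Suppose $V$ is a $0$ varifold over $\U(0,9/2)$ with $(|M|+D)\B(0,4)\le e^{-T}$, and $w$ is a weight on $\B(0,1)$.

Then $\int w\ud\sigma\le T^{-K}e^{-T}$.
\end{theorem}

This is the case of a flat reference plane; it is restated in \cite[\S3.2]{Dim}. The factor given there is $\exp(-F_Q(T))$, where $F_Q(T)$ grows faster than every power of $\log T$.

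\begin{mini}\label{radial}
Fix a smooth nonincreasing $\phi$ with $\phi=1$ on $[0,1/2]$ and $\phi=0$ on $[1,\infty)$, and let $\psi(t)=-\phi'(t)/t$. Given a $\kappa$ varifold and a centre $x$, put $\xi=\p(z)-x$, $\phi_s=\phi(|\xi|/s)$, $\psi_s=\psi(|\xi|/s)$, and
\[
\cE=s^{2-m}\!\int\phi_s\ud M,\quad\cD=s^{2-m}\!\int\phi_s\ud D,\quad\cA=s^{-m}\!\int\psi_s\,\beta\xi\cdot\xi\ud\mu .
\]
A dot denotes $s\,\mathrm d/\mathrm ds$. Suppose the mass over $\B(x,s)$ is at most $Cs^m$, $u$ is a smooth function of $y$, and $\chi$ is $\phi$ or $\psi$. Testing the first variation with $\phi_s\xi$, with $u\chi_s\xi$, and with $\phi_s\nabla u$ yields
\begin{gather}
\dot\cE=\cA+2\cE-\cD+O(\kappa s^3),\label{e:inner}\\
\Bigl(s^{-m}\!\!\int\!\chi_su\ud\mu\Bigr)^{\textstyle\cdot}=s^{-m}\!\!\int\!\chi_s\nabla u\cdot S'\xi\ud\mu+O\bigl((s^{-m}D\B(x,s)+\kappa s)\sup|u|\bigr),\label{e:trans}\\
s^{-m}\!\int\psi_s\nabla u\cdot S'\xi\ud\mu=s^{2-m}\!\int\phi_s\Div_S\nabla u\ud\mu+O(\kappa s^2\sup|\nabla u|).\label{e:outer}
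\end{gather}
The suprema are taken over the part of $\spt\mu$ above $\B(x,s)$.
\end{mini}

\begin{theorem}\label{thm:signed}
Suppose $K\ge1$ and $T$ is sufficiently large in terms of $n$, $Q$, and $K$. Suppose $V$ is an $e^{-3T}$ varifold over $\U(0,5)$ with $(|M|+D)\U(0,5)\le e^{-T}$, and $w$ is a weight on $\B(0,1)$.

Then $\int w\ud\sigma\le T^{-K}e^{-T}$.
\end{theorem}

\begin{proof}
As $K$ is arbitrary, one may assume $K\ge6\cdot4^{Q^2}$ and allow a constant factor in the conclusion.

\emph{Step 1: the induction.} By \ref{thm:cited} and $|\sigma|\le2(|M|+D)$, there is $\Delta\ge2$ such that the conclusion of \ref{thm:cited} holds for all $T\ge1$ with the additional factor $\Delta/2$. Given $0<\kappa_0\le1$, let $\mathscr P(T)$ be the following statement: every $\kappa_0e^{-2T}$ varifold over $\U(0,5)$ with $(|M|+D)\U(0,5)\le e^{-T}$ satisfies $\int w\ud\sigma\le\Delta T^{-K}e^{-T}$ for all weights $w$ on $\B(0,1)$.

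By \ref{compact}, for each $T_0$ there is $\kappa_0$ such that $\mathscr P(T)$ holds for $1\le T\le T_0$. It therefore suffices to deduce $\mathscr P(T)$ from $\mathscr P(t)$, $1\le t\le T-1$, for all $T$ above a threshold \emph{independent of $\kappa_0$}. Constants may now depend on $K$ and $\Delta$, but not on $\kappa_0$ or $T$. The symbol $o(1)$ refers to $T\to\infty$.

Suppose $V$ and $w$ violate $\mathscr P(T)$. Put
\[
d=e^{-T},\quad R=e^{-T/(3m)},\quad\ell=\log T,\quad t_i=t_0^{4^i}\ \ (0\le i\le Q^2),
\]
where $t_0$ is determined by $t_{Q^2}=T^{1/2}$. Thus $t_0^K\ge T^3$ and $\log t_0=c\ell$. Let $\tau=(|M|+D+d\Lm)\llcorner\U(0,5)$, and let $\Omega_t$ be the set of \ref{lem:whit} for $\eta=e^{-t}$. For $x\in\B(0,2)$ and $r\le1$ define
\[
E(x,r)=\sup_{s\ge r}s^{-m}\tau\B(x,s),\qquad g(x,r)=r^2E(x,r),\qquad L(x,r)=-\log E(x,r).
\]
Then $E$ is nonincreasing and $r^mE$ is nondecreasing in $r$. Moreover $E\ge cd$, $\kappa\le d^2$, and $E(x',r)\le2^mE(x,r)$ for $|x-x'|\le r$. If $E(x,s)$ is small and $s\le r$, then \ref{lem:bal}\,(3) gives
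\begin{equation}\label{e:g}
g(x,s)\le C\sup_{s\le s'\le r}(s/s')^2\cD(s')+C(s/r)^2g(x,r).
\end{equation}

\emph{Step 2: localisation.} Write $w=R\sum_{j\ge0}\zeta_j$ with $\zeta_j=\min\{1,(w/R-j)^+\}$, and let $Y_j=\B(0,2)\cap\{|w-jR|\le2R\}$. At most $2/R$ of the $\zeta_j$ are nonzero, and $\sum\tau(Y_j)\le Cd$. Hence, for some $j$, the pair $\zeta=\zeta_j$, $Y=Y_j$ satisfies
\[
\int\zeta\ud\sigma-R^{-1/2}\tau(Y)\ge cT^{-K}d,\qquad\text{whence}\quad\tau(Y)\le CR^{1/2}d .
\]
Let $O=\{w>(j+2)R\}$. Then $\zeta=1$ within distance $R$ of $O$, and $O\cup Y$ contains the $R$ neighbourhood of $\{\zeta>0\}$. Put
\[
\mathfrak m=\tau(O\cap\Omega_{t_0/2})+e^{-t_0/4}d .
\]

Suppose $\frac14\log t_0\le t\le t_0/2$ and $0\le\varphi\le\zeta$ is adapted to $\Omega_t$. Then
\begin{equation}\label{e:up}
\int\varphi\ud\sigma\le Ct^{-K}\mathfrak m .
\end{equation}
Indeed, on $\Omega_t$ one applies \ref{lem:whit}\,(3), whose hypothesis with $\delta=Ct^{-K}$ follows from \ref{lem:whit}\,(1) and a rescaled $\mathscr P(t-C)$. By \ref{lem:good}, the set $\Omega_{t_0/2}\setminus\Omega_t$ contributes at most $Ce^{-t}\mathfrak m$, and the complement of $\Omega_{t_0/2}$ at most $Ce^{-t_0/2}d$.

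Taking $\varphi=\zeta$ shows $\mathfrak m\ge cT^{-K}d$, hence $\tau(O\cap\Omega_{t_0/2})\ge\mathfrak m/2$. Since $\int\zeta\ud\sigma\ge0$, applying \eqref{e:up} to $\zeta-\varphi$ gives the two-sided bound
\begin{equation}\label{e:two}
\Bigl|\int\varphi\ud\sigma\Bigr|\le Ct^{-K}\mathfrak m .
\end{equation}

\emph{Step 3: the exceptional set.} For integers $t\in[\frac14\log t_0,t_0/4]$ let $\epsilon_t=t^{-2}$, except that $\epsilon_t=T^{-2}$ for the largest one. Let $Z_t$ be the set of $x\in O$ for which some $r\le R$ satisfies
\[
E(x,r)\le e^{-2t},\qquad|2\cE(r)-\cD(r)|>\epsilon_t\,g(x,r).
\]
Select disjoint such balls whose fivefold enlargements cover $Z_t$. Any finite sum of the corresponding functions $\phi_r$ is at most $\zeta$, and it is adapted to $\Omega_t$ by \ref{lem:whit}\,(2). Separating the balls by the sign of $2\cE-\cD$ and using \eqref{e:two} gives $\tau(Z_t)\le C\epsilon_t^{-1}t^{-K}\mathfrak m$.

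Thus $Y$ and all $Z_t$ lie in a Borel set $Z$ with $\tau(Z)\le C\ell^{-7}\mathfrak m$. For $x\in O\setminus Z$, $r\le R$, and $L=L(x,r)$,
\begin{equation}\label{e:small}
|2\cE(r)-\cD(r)|\le\begin{cases}CL^{-2}g(x,r)&\text{if }\log t_0\le L<t_0/2,\\T^{-2}g(x,r)&\text{if }L\ge t_0/2.\end{cases}
\end{equation}
Let $A$ be the set of $x\in O\cap\Omega_{t_0/2}\setminus Z$ such that
\begin{equation}\label{e:dens}
\tau(Z\cap\B(x,s))\le\ell^{-5}\tau\B(x,s)\quad\text{for all }s>0 .
\end{equation}
Besicovitch's covering theorem yields $\tau(A)\ge\mathfrak m/4\ge cT^{-K}d$. The remaining steps contradict this.

\emph{Step 4: monotonicity.} Suppose $x\in O\setminus Z$, $r\le R$, $L(x,r)\ge t_0/2$, and $\gamma=g(x,r)^{1/2}$. Then
\begin{equation}\label{e:mon}
g(x,s)\le C\gamma^2\quad\text{whenever $s\le r$ and either $s\ge t_0\gamma$ or $L(x,s)\ge t_0/2$}.
\end{equation}
To see this, fix a large constant $\Gamma$. Let $s_1$ be the least radius in $[t_0\gamma,r]$ with $g\le\Gamma\gamma^2$ on $[s_1,r]$. On that interval $L(x,s)\ge\log(s/\gamma)\ge\log t_0$, and $\log(r/\gamma)\le T$. By \eqref{e:small}, both $|2\cE-\cD|$ and its integral with respect to $\mathrm ds/s$ are therefore $o(1)\gamma^2$. Since $\cA\ge0$, \eqref{e:inner} gives $\cE\le C\gamma^2$, hence $\cD\le C\gamma^2$, with $C$ independent of $\Gamma$. By \eqref{e:g} the same holds for $g$. Thus $s_1=t_0\gamma$ if $\Gamma$ is large. If $s<t_0\gamma$ and $L(x,s)\ge t_0/2$, then $g(x,s)\le t_0^2e^{-t_0/2}\gamma^2\le\gamma^2$.

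\emph{Step 5: heights.} Fix $x\in A$. For $t_0\le t\le T^{1/2}$ let $r_t=r_t(x)$ be the largest radius with $L(x,r_t)=t$. Then $0<r_t\le R^2$ and $\tau\B(x,r_t)=e^{-t}r_t^m$.

Let $s_0=t_0\,g(x,r_{t_0})^{1/2}$. By \eqref{e:mon}, $E(x,s_0)\le Ct_0^{-2}$. Applying \ref{lem:bal}\,(2) to $\B(x,2s)$ for $s=s_0,2s_0,4s_0,\ldots$ yields sets $P_s$ such that $P_{2s}$ lies within distance $s$ of $P_s$. Hence $P_0=P_{s_0}$ has at most $Q$ points, and $u(y)=\dist(y,P_0)$ is at most $Cs$ on the support above $\B(x,s)$ for $s_0\le s\le R$.

Suppose $r_{t_0}\le r\le R/100$, $L=L(x,r)$, and $\gamma=g(x,r)^{1/2}$. It is claimed that
\begin{gather}
r^{-m}\int_{\p^{-1}\B(x,r)}u^2\ud\mu\le CL^2\gamma^2,\label{e:L2}\\
u(y)\le CL\gamma\quad\text{whenever }(x',y)\in\spt\mu,\ x'\in\B(x,r)\setminus Z.\label{e:fibre}
\end{gather}
For a centre $x'$, let $I(s)=s^{-m}\int\phi_su^2\ud\mu$, and let $F(s)$ be the supremum of $u$ on the support above $\B(x',s)$. Approximating $u$ by smooth functions, \eqref{e:trans} gives
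\begin{equation}\label{e:chain}
|\dot I|\le Cg(x',s)^{1/2}I^{1/2}+CE(x',s)F^2 .
\end{equation}
Take first $x'=x$ and $t_0\gamma\le s\le2r$. As $t_0\gamma\ge cs_0$ by \eqref{e:mon}, one has $F\le Cs$. Hence $|\dot I|\le C\gamma(I+\gamma^2)^{1/2}$ and $I(t_0\gamma)\le Ct_0^2\gamma^2$. The interval has logarithmic length at most $L$, and $t_0\le L$. This proves \eqref{e:L2}.

Next, take $x'\in\B(x,r)\setminus Z$. Then $x'\in O$, and $\gamma'=g(x',r)^{1/2}$ is comparable to $\gamma$. Let $I^*$ be the supremum of $I$ on $[t_0\gamma',4r]$. On $[r,4r]$, \eqref{e:L2} gives $I\le CL^2\gamma^2$. By \ref{mono}, $F(s)^2\le C(I(4s)+s^2)$. By \eqref{e:mon}, $\int_{t_0\gamma'}^rE(x',s)\ud s/s\le Ct_0^{-2}$. Integrating \eqref{e:chain} therefore yields
\[
I^*\le CL^2\gamma^2+CL\gamma(I^*)^{1/2}+Ct_0^{-2}I^* .
\]
Thus $I^*\le CL^2\gamma^2$ and $F(t_0\gamma')\le CL\gamma$, which proves \eqref{e:fibre}.

\emph{Step 6: excess which does not concentrate.} Keep $x\in A$ fixed and omit it from $g$. By \eqref{e:mon}, the numbers $G_i=t_i^{3/2}g(r_{t_i})^{1/2}$ increase with $i$. Choose $i=i(x)<Q^2$ such that no distance between points of $P_0$ lies in $(G_i,G_{i+1}]$. Then there is $P\subset P_0$ whose points are more than $G_{i+1}$ apart, such that $P_0$ lies within $G_i$ of $P$. Put $k=\ell^3/t_{i+1}$. It is claimed that
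\begin{equation}\label{e:kill}
\tau\bigl(\B(x,4r_t)\setminus\Omega_{t-3\ell}\bigr)\ge k\,e^{-t}r_t^m\quad\text{for }t_{i+1}/2\le t\le t_{i+1}.
\end{equation}

Suppose this fails for some $t$. Let $r=4r_t$ and $G=t_{i+1}^{5/4}g(r)^{1/2}$. By \eqref{e:mon}, $G\le G_{i+1}$ and $G_i=o(1)G$. The function
\[
f(y)=\int_0^{\dist(y,P)}\phi(2s/G)\,s\ud s
\]
is smooth, $|\nabla f|^2\le2f\le\min\{G,\dist(\cdot,P)\}^2$, and $|\nabla^2f|\le C$. By \eqref{e:fibre} and \eqref{e:mon}, $\nabla^2f$ is the identity on the support above $\B(x,r)\setminus Z$. Define
\[
\cH=\varepsilon+s^{-m}\!\int2\psi_sf\ud\mu,\qquad\cP=s^{-m}\!\int\psi_s\nabla f\cdot S'\xi\ud\mu,\qquad\varepsilon=e^{-t_0/2}g(r).
\]
Then $\cP^2\le\cH\cA$. For $r_{t_i}\le s\le r$, the identities \eqref{e:inner}--\eqref{e:outer} together with \eqref{e:small} and \eqref{e:dens} give
\begin{equation}\label{e:sys}
\dot\cE\ge\cA-CT^{-2}g,\qquad|\cP-\cD|+|2\cE-\cD|\le C\ell^{-5}g,\qquad|\dot\cH-2\cP|\le T^{-3}\cH .
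\end{equation}
The last inequality uses $CG^2e^{-t_0}\le T^{-3}\varepsilon$.

By \ref{lem:bal}\,(3) and the choice of $r_t$, one has $\cD(r)\ge cg(r)$, hence $\cP(r)\ge cg(r)$. Split the integral defining $\cP(r)$ according to $\Omega_{t-3\ell}$. Off that set, Schwarz's inequality and the failure of \eqref{e:kill} give the bound $C(k\cH(r)g(r))^{1/2}$. By \ref{lem:whit}\,(2), the mass above $\B(x,r)\cap\Omega_{t-3\ell}$ is at most $CT^{-3}r^m$. That part therefore contributes at most $CT^{-3/2}Gg(r)^{1/2}=o(1)g(r)$. Consequently
\begin{equation}\label{e:start}
g(r)\le Ck\cH(r).
\end{equation}

Let $s_*=\max\{r_{t_i},e^{-t}r\}$ and fix a large constant $\Gamma$. Let $s_1$ be the least radius in $[s_*,r]$ with $g\le\Gamma k\cH$ on $[s_1,r]$. On that interval put $N=\cP/\cH$ and $N_*=2\cE/\cH$. By \eqref{e:sys}, $|N|+|N_*|\le C\Gamma k$ and $|N-N_*|\le C\Gamma\ell^{-5}k$, and
\[
\dot N_*\ge2N(N-N_*)-C\Gamma T^{-2}k\ge-C\Gamma^2(\ell^{-5}k+T^{-2})k .
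\]
The interval has logarithmic length at most $t$, and $kt\le\ell^3$. Hence $N_*\le N_*(r)+k\le Ck$ and $\cD\le Ck\cH$, with $C$ independent of $\Gamma$. Also
\[
\cH(s')\le(s'/s)^{C\Gamma k}\cH(s)\le(s'/s)\cH(s)\quad\text{for }s_1\le s\le s'\le r .
\]
Now \eqref{e:g} and \eqref{e:start} give $g\le Ck\cH$ on $[s_1,r]$, with $C$ independent of $\Gamma$. For large $\Gamma$ this forces $s_1=s_*$. Therefore
\[
g(s_*)\le Ck\cH(s_*),\qquad\cH(s_*)\ge e^{-C\ell^3}g(r)\ge2\varepsilon .
\]
On the other hand, \eqref{e:L2} gives $\cH(s_*)-\varepsilon\le C(L(x,s_*)^2g(s_*)+G_i^2)$. If $s_*=r_{t_i}$, it follows that $1\le Ckt_i^3=C\ell^3/t_i$, which is false. Otherwise it follows that $\cH(s_*)\le Cs_*^2\le Ce^{-t}g(r)$, which is false too. This proves \eqref{e:kill}.

\emph{Step 7: packing.} Fix $i$, let $A_i=\{x\in A:i(x)=i\}$, and put $U_t=\bigcup_{x\in A_i}\U(x,5r_t(x))$. These sets increase with $t$, contain $A_i$, and satisfy $U_{t-4\ell}\subset\Omega_{t-3\ell}$. Since $\tau\B(x,25r_t)\le Ce^{-t}r_t^m$, Vitali's lemma and \eqref{e:kill} give
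\[
\tau(U_t\setminus U_{t-4\ell})\ge ck\,\tau(U_t)\quad\text{for }t_{i+1}/2\le t\le t_{i+1}.
\]
This can be iterated at least $t_{i+1}/(10\ell)$ times, so $\tau(A_i)\le Ce^{-c\ell^2}d$. Summing over $i$ contradicts $\tau(A)\ge ce^{-K\ell}d$.
\end{proof}

\begin{remark}
The proof of \ref{thm:cited} outlined in \cite[\S1.2]{AE} proceeds by induction on $Q$ and heat potentials. Three of its devices are adapted in Steps 6 and 7: a clipped squared distance from finitely many heights, the merging of such heights, and the use of the flux to find excess which does not concentrate.
\end{remark}

\section{Comparison with smooth solutions}\label{s:fits}

In this section the signed estimate is transferred to curved reference surfaces, see \ref{lem:curved}, and these surfaces are corrected, see \ref{lem:correct}.

\begin{mini}\label{normal}
By Brakke \cite[5.8]{Bra}, one may replace $\hh(z,S)$ by its component perpendicular to $S$; this is assumed from now on. Fix a small constant $\varepsilon_0$. A varifold $V\in\mathbf{IV}_m(\U(0,3))$ with mean curvature $\hh$ is \emph{normalised} if $0\in\spt\mu$, the derivatives of $\hh$ of order $0$ to $20$ are bounded by $\varepsilon_0$, and
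\[
|\mu\B(0,s)-Q\al s^m|\le\varepsilon_0s^m\quad\text{for }s\le2 .
\]
This property is preserved by magnification. In this section and in \ref{lem:three}, $V$ is normalised.

A \emph{fit of radius $r\le1$} is the graph $\Sigma$ of a function $f:\R^m\to\R^{n-m}$ of class $5$ such that $[f]=\sum_{i=1}^5\sup|\nabla^if|\le\varepsilon_0$ and $\Sigma\cap\U(0,r)$ has mean curvature $\hh$. The \emph{height} and the \emph{thickness} are
\begin{gather*}
\hgt(\Sigma,s)=\sup\{\dist(z,\Sigma):z\in\spt\mu\cap\U(0,s)\},\\
\omega(s)=\inf_{\Lip u\le1}\ \sup\{|y-u(x)|:(x,y)\in\spt\mu\cap\U(0,s)\}.
\end{gather*}
Clearly $\omega(s)\le2\hgt(\Sigma,s)$.
\end{mini}

\begin{mini}\label{ident}
Suppose $\Sigma$ is a fit of radius $r$ and small height, and restrict $\mu$ to $\U(0,r)$. Let $\pi$ be the nearest point projection onto $\Sigma$, $\nu=z-\pi(z)$, and $\Pi=\Tan(\Sigma,\pi(z))$. Let $\mathrm{II}$, $H$, and $A_\nu$ be the second fundamental form, the mean curvature, and the shape operator of $\Sigma$. Put $J=1-A_\nu$, $j=1/\det J$, $q=|\nu|+b^{1/2}$, and
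\[
M=\pi_\#(j\mu)-Q\Hm\llcorner\Sigma,\qquad D=\pi_\#(b\mu),\qquad\sigma=2M-D .
\]
The differential of $\pi$ is $J^{-1}\Pi$, and $\hh(z,S)=H+O(q)$. Objects on $\Sigma$ are composed with $\pi$ when integrated against $\mu$.

Let $\varphi$ and $u$ be functions on $\R^n$, and let $X$ be a tangent field on $\Sigma$. Suppose $\varphi$ and $X$ are supported in $\U(0,r)$, farther than the height from its boundary. Then
\begin{gather}
\int\varphi b+\nu\cdot S\nabla\varphi\ud\mu=O\Bigl(\int|\varphi||\nu|q\ud\mu\Bigr),\label{c:outer}\\
\int u\Div X+\nabla u\cdot SX\ud\mu=O\Bigl(\int|u|q(|X|+|\nabla X|)\ud\mu\Bigr),\label{c:trans}\\
\int\Div X\ud M=\int\beta\cdot\nabla X\ud\mu+O\Bigl(\int q^2|X|+|\nu|b|\nabla X|\ud\mu\Bigr).\label{c:inner}
\end{gather}
For \eqref{c:outer}, test with $\varphi\nu$ and use $\Div_S\nu=b-H\cdot\nu+O(|\nu|q)$. For \eqref{c:trans}, test with $uX$.

For \eqref{c:inner}, test with $jJX$; the lift $JX$ is that of \cite[\S2.1]{AE}. Its derivative in a normal direction $v$ is $-A_vX$. Its derivative in the tangential direction $Ja$ is $J\nabla_aX-(\nabla_aA)_\nu X+\mathrm{II}(a,JX)$. The two mixed blocks cancel up to $O(|\nu||X|)$. With Codazzi's equation one obtains, up to the error allowed in \eqref{c:inner},
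\begin{gather*}
j\Div_S(JX)=j\Div X-\beta\cdot\nabla X-\nabla^\perp_XH\cdot\nu,\\
JX\cdot S\nabla j=\nabla^\perp_XH\cdot\nu+H\cdot S'X,\qquad-\hh\cdot jJX=H\cdot S'X .
\end{gather*}
The second line uses $j=1+H\cdot\nu+O(|\nu|^2)$ and $\hh\perp S$. This proves \eqref{c:inner}.

Two consequences of \eqref{c:outer} will be used. For functions $\varphi$ on $\Sigma$,
\begin{equation}\label{c:cacc}
\int\varphi^2\ud D\le C\int(\varphi^2+|\nabla\varphi|^2)|\nu|^2\ud\mu .
\end{equation}
For $z_0\in\spt\mu$ and balls $\B(z_0,s)$ as far inside $\U(0,r)$ as above,
\begin{equation}\label{c:sup}
|\nu(z_0)|^2\le Cs^{-m}\int_{\B(z_0,s)}|\nu|^2\ud\mu .
\end{equation}
To prove \eqref{c:sup}, let $u=|\nu|^2$. By \eqref{c:outer}, $\int\nabla\varphi\cdot S\nabla u\ud\mu\le C\int\varphi u\ud\mu$ for $\varphi\ge0$. Write $\phi_s=\phi(|z-z_0|/s)$, so that $\phi_s\,(z-z_0)=-\nabla\varphi$ with $0\le\varphi\le s^2\phi_s$. Testing with $u\phi_s\,(z-z_0)$ shows that $I=s^{-m}\int\phi_su\ud\mu$ satisfies $\dot I\ge-CsI$. Now use \ref{mono}. Compare \cite[\S2.2]{BDF}.
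\end{mini}

\begin{mini}\label{hyp}
The next three lemmas assume that $\Sigma$ is a fit of radius $r$ and that
\[
0<\lambda\le1/2,\qquad0<h\le(\lambda r)^l,\qquad\hgt(\Sigma,r)\le h ,
\]
where $l$ is a large constant. Put
\[
L=\log(1/h),\qquad\eta=h^{1/(4m+4)},\qquad W_i=\Sigma\cap\U(0,(1-i\lambda/20)r).
\]
The letter $\Lambda$ stands for numbers not exceeding $h^{-C/l}$, with $C$ independent of $l$. Examples are constants and fixed powers of $1/\lambda$ and $1/r$. The number $l$ is chosen so large that every such $\Lambda$ occurring below is at most $\eta^{-1/2}$.

By \eqref{c:cacc}, the integral of $q^2$ above $W_1$ is at most $\Lambda h^2$. Let $\Omega\subset\Sigma$ be the set given by \ref{lem:whit} for $\tau=D\llcorner W_1$ and $\eta$, using the chart $\p|\Sigma$. One may take $R=\eta^4$ there.
\end{mini}

\begin{lemma}\label{lem:curved}
Suppose \ref{hyp} holds and $\varphi\ge0$ is Lipschitzian with support in $W_3$.

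Then
\begin{align*}
\int\varphi\ud\sigma&\le L^{-2}\int\varphi\ud D+\eta^3h^2\Lip\varphi,\\
\Bigl|\int\varphi\ud M\Bigr|&\le C\int\varphi\ud D+\eta^3h^2\Lip\varphi .
\end{align*}
\end{lemma}

\begin{proof}
Consider bump functions in $W_1$ with integral one, at scales between $\eta^4$ and $r$. Translating and dilating in the chart, the difference of two of them is $\Div X$ with $|X|+|\nabla X|\le C\eta^{-4(m+1)}=C/h$. By \eqref{c:inner}, their integrals against $M$ differ by at most $\Lambda h$. For a radial bump at the origin at scale $r/4$, that integral is small by \ref{normal}. Hence it is small for all of them.

Suppose $x\in W_2$, $s\le\eta^4$, and $\tau\B(x,s')\le C\eta s'^m$ for $s'\ge s$. Regard the part of $V$ near $x$ as a $1$ varifold over a ball in $\Pi_x=\Tan(\Sigma,x)$, with measures $M_x$, $D_x$ and tilt $b_x$. At points of the support with $|\pi(z)-x|\le Cs'$,
\begin{gather*}
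|\Pi_x(z-\pi(z))|\le Chs',\qquad|j-1|\le Ch,\\
|b-b_x|\le Cs',\qquad b_x\le2b+Cs'^2 .
\end{gather*}
By the first paragraph, the balls about $x$ with radii comparable to $\eta^4$ are balanced. Iterating \ref{lem:bal}\,(1) and using \ref{lem:bal}\,(3) gives
\begin{equation}\label{c:flat}
(|M_x|+D_x)\B(0,10s)\le C\eta s^m .
\end{equation}
Since $s\le\eta^4$, Theorem \ref{thm:signed} applies after rescaling, with $e^{-T}=C\eta$ and $K=3$. For a weight $w$ at scale $s$ about $x$, passing between the flat and the curved measures costs $C(h+s)s^m$. Thus
\[
\int w\ud\sigma\le CL^{-3}\eta s^m,\qquad\Bigl|\int w\ud M\Bigr|\le C\eta s^m .
\]

By \ref{lem:whit}\,(1), this verifies the hypothesis of \ref{lem:whit}\,(3) for $\sigma$ and for $\pm M$. For $x\in W_2\setminus\Omega$, \eqref{c:flat} holds for all $s\le\eta^4$. The Jacobian of $\pi$ on $V$ is $j\det(1-\beta)^{1/2}$. Hence the proof of \ref{lem:good} gives $|M|\le CD$ and $\sigma\le C\eta D$ on $W_2\setminus\Omega$.

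Finally, write $\varphi=\epsilon\sum_{i\ge0}\min\{1,(\varphi/\epsilon-i)^+\}$ with $\epsilon=2\eta^4\Lip\varphi$. Each summand is adapted, and the $R$ neighbourhood of the set where it is positive lies in $\{\varphi>(i-1)\epsilon\}$. Apply \ref{lem:whit}\,(3) to each summand, and note that
\[
\epsilon\sum_{i\ge0}\tau\{\varphi>(i-1)\epsilon\}\le\int\varphi\ud D+2\epsilon\Lambda h^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:correct}
Suppose \ref{hyp} holds, $\Sigma$ is the graph of $f$, and $[f]+h^{1/2}\le\varepsilon_0$.

Then there is a fit $\Sigma'$ of radius $(1-\lambda)r$, the graph of a function $f'$ with $\sup|f'-f|+[f'-f]\le h^{1/2}$, such that
\begin{gather}
\hgt(\Sigma',(1-\lambda)s)\le C\lambda^{-m/2}\omega(s)+\eta^{1/2}h\quad\text{for }h^{2/l}\le s\le r,\label{c:thick}\\
\hgt(\Sigma',(1-\lambda)r)\le C(\lambda r)^{-m/2}h\,\mu(\U(0,r)\cap\{\Theta<Q\})^{1/2}+\eta^{1/2}h .\label{c:dens}
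\end{gather}
\end{lemma}

\begin{proof}
The linearisation of the prescribed mean curvature equation at $\Sigma$ acts on normal fields by
\[
\cL v=\Delta^\perp v+\mathrm{II}\cdot A_v-\bigl(\partial_z\hh[v]+\partial_S\hh[\nabla^\perp v]\bigr)^\perp .
\]
Here the tangent space of the Grassmannian at $\Pi$ is identified with $\operatorname{Hom}(\Pi,\Pi^\perp)$, and $S$ corresponds to $S'$ up to $O(b)$. By interior estimates, the derivatives of $\Sigma$ up to order $12$ are bounded by $\Lambda$ on $W_1$. As $\varepsilon_0$ is small, the Dirichlet problems for $\cL$ and its adjoint $\cL^*$ on $W_i$ are uniquely solvable, with Schauder estimates; see \cite[Chapter 6]{Mor}.

Test the first variation with a normal field $\theta$ supported in $W_3$. The terms $H\cdot\theta$ cancel, and one obtains
\[
\int S'\cdot\nabla^\perp\theta-A_\theta\cdot A_\nu+\theta\cdot(\partial_z\hh[\nu]+\partial_S\hh[S'])\ud\mu=O(\Lambda h^2\|\theta\|_{C^1}).
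\]
Integrate the two terms containing $S'$ by parts, using \eqref{c:trans} with $u$ a component of $\nu$. With $\bar\nu=\pi_\#(\nu\mu)$, this gives
\begin{equation}\label{c:mean}
\Bigl|\int\cL^*\theta\cdot\mathrm d\bar\nu\Bigr|\le\Lambda h^2\|\theta\|_{C^2}.
\end{equation}

Let $\chi$ be a cutoff supported in $W_3$ and equal to $1$ on $W_4$. For $F$ supported in $W_5$, solve $\cL^*\theta_F=F$ in $W_3$ with zero boundary values. The commutator $[\cL^*,\chi]\theta_F$ is supported away from $W_5$, and the total variation of $\bar\nu$ is at most $Ch$. By interior estimates, the functional $F\mapsto-\int[\cL^*,\chi]\theta_F\cdot\mathrm d\bar\nu$ is therefore represented by a normal field $Qv_0$ with $\|v_0\|_{C^7(W_6)}\le\Lambda h$. The functional vanishes on $\cL^*\theta$ for $\theta$ supported in $W_5$, so $\cL v_0=0$. Applying \eqref{c:mean} to $\chi\theta_F$ yields
\begin{equation}\label{c:weak}
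\Bigl|\int F\cdot\mathrm d\bar\nu-Q\int F\cdot v_0\ud\Hm\Bigr|\le\Lambda h^2\|F\|_{C^{1/4}} .
\end{equation}

By the contraction principle there is a normal field $v$ on $W_6$, with the boundary values of $v_0$, whose normal graph has mean curvature $\hh$ and for which $\|v-v_0\|_{C^{2,1/4}}\le\Lambda h^2$. Interior estimates give $\|v\|_{C^6(W_7)}\le\Lambda h$. Cut $v$ off between $W_8$ and $W_7$ to obtain $f'$ and $\Sigma'$. This is a fit of radius $(1-\lambda/2)r$.

Let $\epsilon=h^2$. For $x\in W_9$, let $\bar\nu_\epsilon(x)$ and $m_\epsilon(x)$ be the integrals against $\bar\nu$ and $\pi_\#\mu$ of the bump $\phi(|\cdot-x|/\epsilon)$, normalised to have integral one over $\Sigma$. Averaging a bounded field in this way produces an $F$ with $\|F\|_{C^{1/4}}\le C\epsilon^{-1/4}$. By duality, \eqref{c:weak} gives
\[
\int_{W_9}|\bar\nu_\epsilon-Qv|\ud\Hm\le\Lambda h^{3/2}.
\]
Let $o(x)$ be the diameter of $\{\nu(z):z\in\spt\mu,\ |\pi(z)-x|\le\epsilon\}$. Off $\Omega$, \eqref{c:flat} shows $m_\epsilon=Q+O(\eta)$ and $\pi_\#\mu\le C\Hm$. Hence, if $z\in\spt\mu$ and $x=\pi(z)\in W_9\setminus\Omega$,
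\[
\dist(z,\Sigma')\le|\nu-v(x)|\le C\bigl(o(x)+|\bar\nu_\epsilon-Qv|(x)+\eta h\bigr),
\]
and $|\bar\nu_\epsilon-Qv|(x)\le\Lambda h$. By \eqref{c:flat} and \ref{lem:whit}\,(1), the mass above $W_9\cap\Omega$ is at most $\Lambda h^2/\eta$. Therefore, for $h^{2/l}\le s\le r$,
\begin{equation}\label{c:L2}
\int_{\B(0,(1-\lambda/2)s)}\dist(z,\Sigma')^2\ud\mu\le C\int_{\Sigma\cap\B(0,(1-\lambda/2)s+h)\setminus\Omega}o^2\ud\Hm+C\eta^2h^2 .
\end{equation}

Points of $\spt\mu\cap\U(0,s)$ satisfy $|y-y'|\le2\omega(s)+|x-x'|$, and the normal spaces of $\Sigma$ are almost vertical. Thus $o\le C(\omega(s)+\epsilon)$ in \eqref{c:L2}. Now \eqref{c:sup}, applied to $\Sigma'$ with balls of radius $\lambda s/4$, gives \eqref{c:thick}.

For $x\in W_9\setminus\Omega$, the fibre $\pi^{-1}\{x\}$ meets $\spt\mu$ by \eqref{c:flat}. Suppose it contains a point $z$ with $\Theta(z)\ge Q$. By \ref{mono} and \eqref{c:flat}, the ball $\B(z,4\epsilon)$ contains all but $C\eta\epsilon^m$ of the mass in the cylinder of radius $4\epsilon$. Using \ref{mono} again, $o(x)\le C\epsilon$. The remaining $x$ form a set of measure at most $C\mu(\U(0,r)\cap\{\Theta<Q\})$, and there $o\le2h$. Now \eqref{c:L2} and \eqref{c:sup} give \eqref{c:dens}.
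\end{proof}

\begin{remark}
Correcting a reference surface by a solution of the linearised equation, and then solving the nonlinear one, is the scheme of \cite{BDF}. It is also used in \cite[\S7]{AE}.
\end{remark}

\section{Unique continuation and regularity}\label{s:uc}

In this section the three spheres inequality \ref{lem:three} is iterated to give the regularity criterion \ref{thm:uc}. The main results follow in \ref{proofA} and \ref{proofB}.

\begin{lemma}\label{lem:three}
Suppose \ref{hyp} holds with $\lambda=L^{-3}$, and suppose $2\le k\le L^2$, $h^{2/l}\le s_2\le s_1\le r$, and
\[
L^{1/2}\le k\log(r/s_1),\qquad k\log(r/s_2)\le L,\qquad\hgt(\Sigma,s_1)\ge h(s_1/r)^k .
\]

Then, with $k'=(1+CL^{-1/4}+Cr)k$,
\[
(s_2/s_1)^{k'}\hgt(\Sigma,s_1)\le L^C\bigl(\hgt(\Sigma,s_2)+\eta^{1/2}h\bigr).
\]
\end{lemma}

\begin{proof}
On $\Sigma$ let $\rho=|\cdot-\pi(0)|$, $\chi=|\nabla\rho|^2$, and $\xi=\rho\nabla\rho/\chi$. Then $\xi\cdot\nabla\rho=\rho$, the quantities $\nabla\xi-1$ and $\nabla\chi$ are $O(\rho)$, and $\Lip\Div\xi\le C$. Put
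\[
s_a=(1+\lambda)s_1,\qquad s_b=(1-\lambda)r,\qquad s_c=(1-\lambda)s_2 .
\]
For $s_c\le s\le s_b$ let $\zeta=(1-\rho^2/s^2)^+$, and define
\begin{gather*}
\cE=s^{2-m}\!\int\zeta^4\ud M,\quad\cD=s^{2-m}\!\int\zeta^4\ud D,\quad\cA=8s^{-m}\!\int\zeta^3\chi\,\beta\xi\cdot\xi\ud\mu,\\
\cP=8s^{-m}\!\int\zeta^3\chi\,\nu\cdot S\xi\ud\mu,\qquad\cH=\eta h^2+8s^{-m}\!\int\zeta^3\chi|\nu|^2\ud\mu .
\end{gather*}
Then $\cP^2\le\cH\cA$. Errors of size $\Lambda h^3$ or $\Lambda\eta^3h^2$ are at most $s\cH$.

Applying \eqref{c:cacc} with $\varphi=\zeta^{5/2}$ and Schwarz's inequality gives $s^{2-m}\int\zeta^4|\nu|q\ud\mu\le Cs\cH$. Now use \eqref{c:outer} with $\varphi=\zeta^4$, \eqref{c:trans} with $u=|\nu|^2$ and $X=\zeta^3\chi\xi$, and \eqref{c:inner} with $X=\zeta^4\xi$. Together with \ref{lem:curved}, and writing $\delta=L^{-2}$, they give
\begin{gather*}
\cP=\cD+O(s\cH),\qquad\dot\cH=2\cP+O(s\cH),\qquad\dot\cE=\cA+2\cE-\cP+O(s|\cP|+s\cH),\\
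2\cE\le(1+\delta)\cP+Cs\cH,\qquad|\cE|\le C(\cD+\cH).
\end{gather*}

One has $\cH(s_b)\le Ch^2$ and, by \eqref{c:sup}, $\cH(s_a)\ge L^{-C}\hgt(\Sigma,s_1)^2$. By the mean value theorem and the hypotheses, some $s_0\in[s_a,s_b]$ satisfies $\dot\cH\le2(1+CL^{-1/4})k\cH$. Hence $2\cE\le k_0\cH$ at $s_0$, where $k_0=(1+CL^{-1/4}+Cr)k$.

Let $N$ solve $\dot N=-\Gamma(\delta N^2+sN)$ with $N(s_0)=k_0$, where $\Gamma$ is a large constant. Since $\delta k\log(s_0/s_c)\le C/L$, one has $k\le N\le k'$ on $[s_c,s_0]$. The function $\cW=2\cE-N\cH$ satisfies
\[
\dot\cW-2N\cW\ge2\frac{(\cP-N\cH)^2}{\cH}+2(N-1)(\cP-2\cE)-\dot N\cH-Cs(|\cP|+N\cH).
\]
The negative part of the second term and the last term together are at most
\[
C(\delta N+s)|\cP|+CsN\cH\le2\frac{(\cP-N\cH)^2}{\cH}+C(\delta N^2+sN)\cH .
\]
For large $\Gamma$, therefore, $\dot\cW-2N\cW\ge2(\cP-2\cE)^+$. In particular $\cW\le0$ on $[s_c,s_0]$. Moreover
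\[
\dot\cH-2N\cH=2\cW+2(\cP-2\cE)+O(s\cH).
\]
Thus $Y=\cH-\cW$ satisfies $Y\ge\cH$ and $\dot Y\le(2k'+Cs)Y$, whence
\[
\cH(s_a)\le C(s_a/s_c)^{2k'}Y(s_c).
\]
By \eqref{c:cacc}, $Y(s_c)\le L^C(\hgt(\Sigma,s_2)^2+\eta h^2)$. As $k'\lambda\le1$, the conclusion follows.
\end{proof}

\begin{remark}
The function $\cW$ is a linear form of Almgren's frequency, in the manner of Weiss \cite{Wei}. The field $\xi$ is the usual one in frequency arguments with variable coefficients, see Garofalo and Lin \cite{GL}. That a one-sided comparison of mass and tilt suffices for such an argument is an insight of \cite{AE}.
\end{remark}

\begin{mini}\label{init}
Suppose $V$ has smooth mean curvature $\hh$ and its magnifications at $0$ converge to the plane $\R^m\times\{0\}$ with multiplicity $Q$. Under magnification $\hh$ tends to $0$ with all derivatives, and the supports converge by \ref{mono}. Hence all sufficiently strong magnifications are normalised. By the implicit function theorem they possess a fit of radius $1$ whose height and whose norm $[f]$ are as small as desired.
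\end{mini}

\begin{theorem}\label{thm:uc}
Suppose $V$ is as in \ref{init} and $\omega(s)=O(s^i)$ as $s\to0$ for every positive integer $i$.

Then $0$ is a regular point.
\end{theorem}

\begin{proof}
Let $a=1/(32m+32)$; one may assume $l\ge2/a$. For a large $L_0$ put
\[
L_j=(1+a)^jL_0,\qquad h_j=e^{-L_j},\qquad\lambda_j=L_j^{-3}.
\]
Magnify so that $V$ is normalised, $\omega(s)\le s^{4l}$ for $s\le1$, and there is a fit $\Sigma_0$ of radius $R_0=1$ with height at most $h_0$ and norm at most $\varepsilon_0/2$. Define
\[
\rho_j=\sup\{s\le1:\omega(s)\le L_j^{-3m}h_j\},\qquad R_{j+1}=(1-\lambda_j)^2\min\{R_j,\rho_{j+1}\}.
\]
Then $\rho_j\ge h_j^{1/(2l)}$ and $R_j\ge\frac12h_j^{1/(2l)}$.

Suppose $\Sigma_j$ is a fit of radius $R_j$ and height at most $h_j$. Apply \ref{lem:correct} with $(r,h,\lambda)=(R_j,h_j,\lambda_j)$. It yields a fit $\Sigma_{j+1}$ of radius $(1-\lambda_j)R_j$ such that
\begin{equation}\label{u:ht}
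\hgt(\Sigma_{j+1},(1-\lambda_j)s)\le CL_j^{3m/2}\omega(s)+h_{j+3}\quad\text{for }h_j^{2/l}\le s\le R_j .
\end{equation}
In particular $\hgt(\Sigma_{j+1},R_{j+1})\le h_{j+1}$. Since $\sum h_j^{1/2}\le\varepsilon_0/2$, the construction continues indefinitely, and the fits converge in $C^5$.

If $\inf R_j>0$, then near $0$ the support lies in the limit fit. That fit is smooth by elliptic regularity, and $\delta V$ vanishes on fields tangent to it. The constancy theorem \cite[4.6\,(3)]{All} then shows that $0$ is regular.

Suppose instead that $R_j\to0$, and let $\Delta_j=\log(R_j/\rho_{j+1})$. Since $\log(R_j/R_{j+1})\le\Delta_j^++3\lambda_j$, there are arbitrarily large $j$ with $\Delta_j\ge L_j^{-1/2}$. For such $j$, consider $\Sigma_{j+1}$ with $h=h_j$ and
\begin{gather*}
r=(1-\lambda_j)R_j,\qquad s_1=(1+\lambda_j)\rho_{j+1},\qquad s_2=(1-\lambda_j)^2\rho_{j+2},\\
k=(1+L_j^{-1/4})\,aL_j/\Delta_j .
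\end{gather*}
As $\Delta_j\le L_{j+1}/(2l)$, one has $2\le k\le L_j^2$. By \eqref{u:ht} and the definition of the $\rho_j$, the heights of $\Sigma_{j+1}$ satisfy
\[
\hgt(\Sigma_{j+1},r)\le h_j,\qquad\hgt(\Sigma_{j+1},s_1)\ge L_j^{-C}h_{j+1},\qquad\hgt(\Sigma_{j+1},s_2)\le h_{j+2}.
\]
If $k\log(r/s_2)\le L_j$, then all hypotheses of \ref{lem:three} hold, and that lemma gives
\[
k'\log(s_1/s_2)\ge aL_{j+1}-C\log L_j .
\]
Otherwise the same inequality is immediate, because $k\log(r/s_1)\le2aL_j$. Since $\log(s_1/s_2)=\Delta_{j+1}+O(\lambda_j)$, it follows that
\[
\Delta_{j+1}\ge(1+a)\bigl(1+CL_j^{-1/4}+CR_j\bigr)^{-1}\Delta_j .
\]

Starting from a large such $j$, this inequality propagates and $\Delta_j$ grows geometrically. Hence $\sum R_j<\infty$. The inequality then gives $\Delta_j\ge c'L_j$ for some $c'>0$ and all large $j$. Thus $\rho_{j+1}\le h_j^{c'}$, whereas $\omega(2\rho_{j+1})\ge h_j^2$. This contradicts the hypothesis on $\omega$.
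\end{proof}

\begin{mini}[Proof of Theorem A]\label{proofA}
At regular points the support is clearly pointwise differentiable of every order. Conversely, suppose this holds at a point, which may be taken to be $0$. Every tangent varifold at $0$ is stationary and integral, and by \ref{mono} its support is the plane $\Tan(\spt\mu,0)$. That plane therefore has dimension $m$, and one may take it to be $\R^m\times\{0\}$. By the constancy theorem, $V$ is as in \ref{init} with $Q=\Theta(0)$. Near $0$, the submanifolds in the definition of pointwise differentiability are graphs with Lipschitz constant at most $1$. Hence $\omega$ vanishes to infinite order, and \ref{thm:uc} proves (1).

By \cite[3.5]{All} and \cite[2.9.13]{Fed}, $\mu$ almost every point has the following property. After an isometry it is the origin, $V$ is as in \ref{init} with $Q=\Theta(0)$, and
\[
\mu(\U(0,s)\cap\{\Theta<Q\})=o(s^m)\quad\text{as }s\to0 .
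\]
Start from a strong magnification and the fit of \ref{init}, with height at most a small $h_0>0$. Repeatedly apply \ref{lem:correct} with $r=1$ and $\lambda=1/2$, and magnify by the factor $2$. By \eqref{c:dens}, the heights are bounded by numbers $h_i>0$ with $h_{i+1}\le h_i/2$ and $h_{i+1}/h_i\to0$. The iteration continues because $\sum h_i^{1/2}$ is small and magnification does not increase $[f]$. Consequently $\omega(2^{-i})\le2^{1-i}h_i$, so $\omega$ vanishes to infinite order. By \ref{thm:uc} the point is regular. In view of \ref{mono}, this proves (2).\qed
\end{mini}

\begin{mini}[Proof of Corollary B]\label{proofB}
The assertion is local. By Nash's theorem \cite{Nas}, one may assume that the manifold is a submanifold $N$ of $\R^n$ with $n>m$. A varifold which is stationary in $N$ has, in $\R^n$, mean curvature $\hh(z,S)$ equal to the trace over $S$ of the second fundamental form of $N$ at $z$. This function extends smoothly to all $m$ dimensional planes at points near $N$. Apply Theorem~A, and note that the regular points form a relatively open subset of the support.\qed
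\end{mini}

\begin{thebibliography}{99}
\bibitem{All} W.~K. Allard, On the first variation of a varifold, \emph{Ann. of Math. (2)} 95 (1972), 417--491.
\bibitem{Alm} F.~J. Almgren, Jr., \emph{Almgren's big regularity paper}, World Scientific, 2000.
\bibitem{Bra} K.~A. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton University Press, 1978.
\bibitem{BDD} C.~Brena, S.~Decio, C.~De~Lellis, Remarks and conjectures on stationary varifolds, \emph{Rend. Lincei Mat. Appl.} 36 (2025), 409--443.
\bibitem{BDF} C.~Brena, C.~De~Lellis, F.~Franceschini, $C^\infty$ rectifiability of stationary varifolds, arXiv:2503.00649.
\bibitem{DHLS} C.~De~Lellis, J.~Hirsch, Z.~Lihn, L.~Spolaor, Stationary varifolds with singularities II, arXiv:2609.20647.
\bibitem{Fed} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem{GL} N.~Garofalo, F.-H. Lin, Monotonicity properties of variational integrals, $A_p$ weights and unique continuation, \emph{Indiana Univ. Math. J.} 35 (1986), 245--268.
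\bibitem{Men13} U.~Menne, Second order rectifiability of integral varifolds of locally bounded first variation, \emph{J. Geom. Anal.} 23 (2013), 709--763.
\bibitem{Men} U.~Menne, Pointwise differentiability of higher order for sets, arXiv:1603.08587.
\bibitem{Mor} C.~B. Morrey, Jr., \emph{Multiple integrals in the calculus of variations}, Springer, 1966.
\bibitem{Nas} J.~Nash, The imbedding problem for Riemannian manifolds, \emph{Ann. of Math. (2)} 63 (1956), 20--63.
\bibitem{AE} OpenAI, Almost-everywhere regularity of stationary integral varifolds, preprint, 23 September 2026, github.com/openai/math.
\bibitem{Dim} OpenAI, A codimension-one bound for the singular set of a stationary integral varifold, preprint, 5 October 2026, github.com/openai/math.
\bibitem{Pit} J.~T. Pitts, \emph{Existence and regularity of minimal surfaces on Riemannian manifolds}, Princeton University Press, 1981.
\bibitem{Wei} G.~S. Weiss, A homogeneity improvement approach to the obstacle problem, \emph{Invent. Math.} 138 (1999), 23--50.
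\end{thebibliography}

\end{document}
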